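\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Motivic subvarieties from the flex and Desboves loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

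\begin{document}
\maketitle

\begin{abstract}
The flex locus in $M_{1,3}$ and the Desboves locus in $M_{3,4}$ are algebraic surfaces which are totally geodesic for the Teichm\"uller metric. A general point of either surface determines a four-dimensional integrable subsystem of the rank two Hitchin system. I prove Lam's conjecture that this subsystem is motivic: it is algebraic in the Dolbeault, Betti and de Rham moduli spaces, and it is constant under isomonodromy. It follows that both loci are also totally geodesic for the Weil--Petersson metric.
\end{abstract}

\tableofcontents

\section{Introduction}

Non-abelian Hodge theory puts three algebraic structures on the space of local systems on a curve, and the maps comparing them are transcendental. A subvariety which is algebraic for all three is therefore rare. The familiar examples come from a reduction of structure group or from a geometric operation on local systems, such as pullback along a covering.

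Coverings are also the familiar source of subvarieties of $M_{g,p}$ which are totally geodesic for the Teichm\"uller metric. The first surface of a different kind was the \emph{flex locus} in $M_{1,3}$, found by McMullen, Mukamel and Wright \cite{MMW}. Further examples appear in \cite{EMMW}, and Lam has recently constructed a close analogue of the flex locus, the \emph{Desboves locus} in $M_{3,4}$ \cite{Lam}. The two loci are governed by the root systems $G_2$ and $F_4$.

A point $x$ of either locus carries a plane $W_x$ of quadratic differentials, and the Hitchin fibre over a general $q\in W_x$ contains an abelian surface $B_q$. These surfaces sweep out a fourfold $\cH_{\Dol,x}$ in the moduli space of rank two Higgs bundles. Lam conjectured, with numerical evidence, that $\cH_{\Dol,x}$ is algebraic for all three structures and is preserved by isomonodromy \cite[Conjecture 1.10.1]{Lam}. He observed that the two loci would then be the first Weil--Petersson totally geodesic subvarieties not coming from a covering construction. This paper proves the conjecture.

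\subsection{Summary of results}

Let $F$ be the flex or Desboves locus, and let $\cT_F$ be an irreducible component of its preimage in Teichm\"uller space $\cT$. Call $x\in\cT_F$ \emph{regular} if some $q\in W_x$ has a smooth spectral curve. This dense open condition is the one under which the surfaces $B_q$ are defined.

\begin{thm}\label{main}
There is an irreducible four-dimensional algebraic subvariety $\cH_B$ of the character variety with the following properties.
\begin{enumerate}
\item For every regular $x$, the non-abelian Hodge correspondence identifies $\cH_{\Dol,x}$ with $\cH_B$.
\item The corresponding loci $\cH_{\dR,x}$ of connections are algebraic, and they form an algebraic family which is a union of isomonodromy leaves.
\item The image of $\cH_B$ in the $PSL_2$ character variety is preserved by the stabiliser of $\cT_F$ in the mapping class group.
\end{enumerate}
Moreover, $\cT_F$ is totally geodesic for the Weil--Petersson metric.
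\end{thm}

Section \ref{s:review} collects the results that I use from the literature. Section \ref{s:main} contains the proof. In Sections \ref{ss:vanishing} and \ref{ss:formal} I show that the linear equations of $F$ in period coordinates hold to all orders for the WKB periods of a four-dimensional family of opers. Section \ref{ss:cyl} turns these formal equations into exact trace identities and defines $\cH_B$. In Sections \ref{ss:chart} and \ref{ss:lines} a Liouville argument shows that the twistor lines through $\cH_{\Dol,x}$ satisfy the same identities. Section \ref{ss:dR} treats the de Rham structure. The consequences for hyperbolic surfaces are in Section \ref{s:hyp}, and Appendix \ref{s:ode} proves two estimates for periodic differential equations.

\subsection{The physical heuristic}

The proofs do not depend on this subsection. Gaiotto, Moore and Neitzke describe a twistor line by functions $X_\gamma(\zeta)$ indexed by cycles on the spectral curve \cite{GMN1,GMN2}. Across certain rays $X_\delta$ is multiplied by a product $\prod_j(1+X_{\gamma_j})^{m_j\langle\delta,\gamma_j\rangle}$. We would like to impose $X_\delta=1$ for every $\delta$ whose period vanishes identically along $F$. This is consistent with a jump if the $\gamma_j$ have equal periods and $\sum m_j\langle\delta,\gamma_j\rangle=0$. For the cycles that vanish on the discriminant, both conditions follow from the root system (Lemma \ref{vanishing}).

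For our differentials the rays are dense, and I do not use this description of the twistor lines. I do borrow from \cite{GMN1} the idea that a Riemann--Hilbert problem with small jumps has a unique solution. The use of the universal singular terms at the discriminant in Section \ref{ss:formal} is akin to the ``gap condition'' of \cite{HK}.

\subsection{Notation and conventions}

A point $x\in\cT$ is a curve $A$ of genus $g$ with a reduced divisor $P$ of degree $p$, and $n=3g-3+p$ is $3$ or $10$. The cotangent space at $x$ is $Q_x=H^0(A,K^2(P))$.

A differential $q\in Q_x$ is \emph{simple} if its zeros are simple and it has a pole at each point of $P$. Its spectral curve $\Sigma\to A$ is then the smooth double cover on which $\omega=\sqrt q$ is defined, with involution $\iota$. Put $H=H^1(\Sigma,\C)^-$, the anti-invariant cohomology. It has dimension $2n$, and $H^{1,0}=Q_x/\omega$. Cycles on $\Sigma$ are regarded as elements of $H^*$, and the spaces $H$ for nearby differentials are identified by parallel transport. The class $\omega\in H$ gives period coordinates on the space of simple differentials.

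\section{Review of the two loci, Higgs bundles and opers}\label{s:review}

\subsection{The flex and Desboves loci}

I use the following facts from \cite{MMW} and \cite[Theorem 1.2.1 and \S\S1.3, 1.4, 1.7]{Lam}.
\begin{itemize}
\item[(F1)] $\cT_F$ is a totally geodesic complex surface. The differentials generating its geodesics form a $GL_2^+(\R)$-invariant holomorphic bundle of planes $W_x\subset Q_x$. The locus $\cN$ of simple differentials in this bundle is defined in period coordinates by linear equations over $\mathbb Q$.
\item[(F2)] For \emph{general} $x$, meaning outside a proper algebraic subset of $F$, there is a map $\pi:A\to\mathbb P^1$ such that the lines in $W_x$ are spanned by differentials $q_t$ with divisor $\pi^{-1}(t)-P$. The sheets of $\Sigma\to\mathbb P^1$ are indexed by the short roots $\alpha$ of $G_2$ or $F_4$, with $\iota\alpha=-\alpha$. On the sheet $\alpha$ we have $\omega=\langle\alpha,\omega_{\mathfrak h}\rangle$, for a multivalued form $\omega_{\mathfrak h}$ with values in the Cartan subalgebra. The monodromy group is the Weyl group. The local monodromy is $-1$ at $t$, a reflection at each branch value of $\pi$, and trivial elsewhere.
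\end{itemize}

Write $W_x^\circ$ for the simple differentials in $W_x$, and $H'\subset H$ for the tangent space of $\cN$. This space is rational, has dimension four and contains $W_x/\omega$. Hence $H'=W_x/\omega\oplus\overline{W_x/\omega}$ is a Hodge substructure. It defines the abelian surface $B_q\subset\operatorname{Prym}(\Sigma/A)$. Let $H''$ be its orthogonal complement, so that $H=H'\oplus H''$ as local systems on $\cN$.

Let $N_x\subset Q_x$ be the conormal space of $\cT_F$. The image in $T_x\cT$ of a tangent vector $\eta\in H$ pairs with $\nu\in Q_x$ as a constant times $\int_\Sigma(\nu/\omega)\wedge\eta$. Therefore
\begin{equation}\label{normal}
(H'')^{1,0}=N_x/\omega\qquad\text{for every }q\in W_x^\circ .
\end{equation}
In particular $Q_x=W_x\oplus N_x$ for regular $x$.

\subsection{Higgs bundles and twistor lines}

Let $\cM_B$ be the variety of irreducible $SL_2$-local systems on $A\setminus P$ whose local monodromies are $-1$ times a nontrivial unipotent. Let $\cM_{\dR}$ be the corresponding space of logarithmic connections. Let $\cM_{\Dol}$ be the space of stable rank two Higgs bundles with determinant $\mathcal O(-P)$, weights $(\frac12,\frac12)$, and trace-free Higgs field with nonzero nilpotent residues.

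These smooth varieties underlie one hyperk\"ahler manifold \cite{Sim90,BB}, so the comparison maps are real analytic. Over $\C$ the twistor space is the smooth quasi-projective variety $\cM_{\Hod}$ of $\zeta$-connections \cite{Sim97,Moc}. For a harmonic bundle with Chern connection $D$, the twistor line is the holomorphic section given for $\zeta\ne0$ by the flat connection
\[
\nabla_\zeta=\zeta^{-1}\varphi+D+\zeta\varphi^* .
\]

Fix a spin structure. The Hitchin section $\sigma$ sends $q$ to $K^{1/2}\oplus K^{-1/2}(-P)$ with Higgs field $\left(\begin{smallmatrix}0&q\\1&0\end{smallmatrix}\right)$. For $|\zeta|=1$ it parametrises the Fuchsian component $\cT\subset\cM_B$, and $\sigma(0)$ is the uniformising representation of $x$ \cite{Wolf,BAG}. The fibre over a simple $q$ is the Prym variety, with origin $\sigma(q)$.

\begin{defn}
For regular $x$, let $\cH^\circ_{\Dol,x}=\bigcup_{q\in W_x^\circ}B_q$, and let $\cH_{\Dol,x}$ be its closure.
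\end{defn}

\begin{remark}
I work throughout in the smooth varieties above. The subvarieties of the polystable moduli spaces in \cite{Lam} are obtained by taking closures. Changing the spin structure or the signs of the local monodromies twists everything by a character of order two. This is why Theorem \ref{main}(3) is stated in $PSL_2$.
\end{remark}

\subsection{Opers and WKB periods}

Let $Q$ be a projective structure on $A\setminus P$ with cusps, so that $Q=-1/4z^2+O(1/z)$ at each puncture. For simple $q$, the opers
\begin{equation}\label{oper}
\psi''=(\eps^{-2}q+Q)\psi
\end{equation}
define a section of $\cM_{\Hod}$ through $\sigma(q)$. The odd part of the formal logarithmic derivative of $\psi$ is a series $\eps^{-1}\omega+\eps S_1+\eps^3S_3+\cdots$ of anti-invariant meromorphic forms on $\Sigma$. These forms have no residues and do not depend on the coordinate \cite{KT}. Denote their classes in $H$ by
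\[
V=\eps^{-1}\omega+\eps V_1+\eps^3V_3+\cdots .
\]
Replacing $Q$ by $Q+\nu$ adds $\nu/2\omega$ to $V_1$.

Two branch points of $\Sigma\to A$ will collide in one of two ways: up to a unit, $q_t=(w^2-t)\,dw^2$ or $q_t=(z-t)z^{-1}dz^2$. Give the vanishing cycle multiplicity $m=1$ in the first case and $m=2$ in the second. The monodromy in $t$ is the $m$-th power of its Dehn twist. Put
\[
G(a)=a\log(\eps a)-a+\sum_{k\ge1}\frac{B_{2k}(1/2)}{2k(2k-1)}\,a^{1-2k},
\]
where the $B_{2k}$ are the Bernoulli polynomials.

\begin{prop}\label{local}
\begin{enumerate}
\item \emph{\cite{AKT,KKKT}} Near a collision there is a change of coordinate, formal in $\eps$ with coefficients holomorphic in the coordinate and in $t$, which takes \eqref{oper} to
\[
\eps^2\psi''=\Big(\frac{w^2}4-E\Big)\psi
\qquad\text{or}\qquad
\eps^2\psi''=\Big(\frac14-\frac Ez-\frac{\eps^2}{4z^2}\Big)\psi
\]
respectively. Here $E$ is a power series in $\eps$ with coefficients holomorphic in $t$.
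\item \emph{\cite{Tak,KoT}} For these equations the period of the vanishing cycle is $\pm2\pi iE/\eps$. The regularised integral of the odd WKB form between the two points at infinity is $\pm mG(E/\eps)$, up to a constant multiple of $E/\eps$.
\end{enumerate}
\end{prop}

Suppose that several collisions occur at $t=0$, with vanishing cycles $\gamma_j$, and put $a_j=V(\gamma_j)/2\pi i$. Cut a cycle $\delta$ into arcs which cross the vanishing annuli and arcs which avoid them. Proposition \ref{local} then gives
\begin{equation}\label{gap}
V(\delta)=\sum_j m_j\langle\delta,\gamma_j\rangle\,G(a_j)+(\text{a series with coefficients holomorphic at }t=0).
\end{equation}
The sign is the same for both types of collision, by the Picard--Lefschetz formula, and I absorb it into the intersection pairing. The coefficients of the $a_j$ are holomorphic at $t=0$.

\begin{lemma}\label{V0}
Consider a germ of a section of $\cM_{\Hod}$ through a point $\xi\in\operatorname{Prym}(\Sigma/A)$. Its WKB periods begin $\eps^{-1}\omega+V_0$, where the $(0,1)$-part of $V_0\in H$ is, up to sign, a logarithm of $\xi$.
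\end{lemma}
\begin{proof}
Cover $A$ by discs on which $\varphi$ has a cyclic vector $e_i$. This gives scalar equations $\eps^2\psi''=(q+\eps q_i+\cdots)\psi$. The residue condition implies that $q_i$ has at most simple poles on $P$, so the constant term $q_i/2\omega$ of the odd WKB form is holomorphic on $\Sigma$. On overlaps its integral jumps by $\pm\frac12\log(g_{ij}/\iota^*g_{ij})$, where the $g_{ij}=e_j/e_i$ are transition functions of the spectral line bundle. Thus $e^{2V_0}$ is the holonomy of a holomorphic connection on $\xi^{\pm2}$.
\end{proof}

\section{Motivicity of the integrable subsystems}\label{s:main}

\subsection{Vanishing cycles}\label{ss:vanishing}

Let $x$ be general. The complement of $W_x^\circ$ is the union of the lines $\C q_b$, where $b$ is a branch value of $\pi$.

\begin{lemma}\label{vanishing}
The cycles $\gamma_j$ which vanish as $t\to b$ are linearly independent. They can be oriented so that
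\[
\gamma_i-\gamma_j\in\Ann(H')\qquad\text{and}\qquad v:=\sum_jm_j\langle\,\cdot\,,\gamma_j\rangle\in H'.
\]
\end{lemma}
\begin{proof}
Let $s_\beta$ be the reflection at $b$. A short root $\alpha\neq\pm\beta$ has $\langle\alpha,\beta^\vee\rangle\in\{0,\pm1\}$. On the sheets with pairing $0$ nothing collides. The sheets with pairing $\pm1$ give ramification points of $\pi$, where two zeros collide. If $\beta$ is short, the sheets $\pm\beta$ give one point of $P$, where a zero meets a pole.

Write $\omega_{\mathfrak h}=\omega_++\beta^\vee\omega_-$, with $\omega_+$ fixed by $s_\beta$. Along a small circle enclosing $b$ and $t$, the form $\omega_-$ is single-valued and $\omega_+$ changes sign. A cycle with $m=1$ covers this circle twice and has pairing $\pm1$. A cycle with $m=2$ covers it once and has pairing $\pm2$. In both cases the period is $\pm2\oint\omega_-$. Orient the cycles so that the periods agree. They then agree on an open subset of $\cN$, which proves the first assertion.

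The monodromy about $b$ preserves $H'$ and changes $\omega$ by $\pm\omega(\gamma_1)v$, so $v\in H'$. Finally, the complement of the cycles in $\Sigma$ is connected, because it contains the branch points over the other poles. So the cycles are independent.
\end{proof}

\begin{eg}\label{counts}
For the flex locus the multiplicities are $(2,1)$ when $\beta$ is short and $(1)$ when $\beta$ is long. For the Desboves locus they are $(2,1,1,1,1)$ and $(1,1,1)$.
\end{eg}

\begin{lemma}\label{irred}
The local systems $H'$ and $H''$ are irreducible and not isomorphic.
\end{lemma}
\begin{proof}
The Weyl group has four (for $G_2$) or five (for $F_4$) orbits on pairs of short roots, and two or three orbits on pairs of short root lines. So the odd part $\mathbb V$ of the permutation representation has exactly two irreducible constituents. As $t$ varies, $H$ is the middle convolution of $\mathbb V$ with the quadratic Kummer system. Middle convolution takes an irreducible local system to one that is irreducible or zero \cite[Chapter 2]{Katz}. Hence the two nonzero summands $H'$ and $H''$ are irreducible. The first has rank $4$, and the second has rank $2$ or $16$.
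\end{proof}

\subsection{The WKB periods lie in $H'$}\label{ss:formal}

\begin{prop}\label{formal}
For general $x$ there is a projective structure $Q$, unique modulo $W_x$, such that every coefficient of $V$ lies in $H'$ for every $q\in W_x^\circ$.
\end{prop}
\begin{proof}
Start with any $Q$. Let $k\ge1$, and suppose that the coefficients of order less than $2k-1$ lie in $H'$. Let $\tau(q)$ be the $H''$-component of $V_{2k-1}$. It is homogeneous of degree $\frac12-k$ in $q$.

I claim that $\tau$ grows at most logarithmically as $t\to b$. By Lemma \ref{vanishing} and the inductive hypothesis, $a_j-a_1=O(\eps^{2k-1})$. For $\delta\in\Ann(H')$ we have $\sum m_j\langle\delta,\gamma_j\rangle=v(\delta)=0$. So the singular part of \eqref{gap} is
\[
\sum_jm_j\langle\delta,\gamma_j\rangle\big(G(a_j)-G(a_1)\big)
=\sum_jm_j\langle\delta,\gamma_j\rangle(a_j-a_1)\log(\eps a_1)+O(\eps^{2k+1}).
\]
The coefficient of $\eps^{2k-1}$ is $O(|\log|t-b||)$, as claimed.

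For $\nu\in N_x$ the periods of $\nu/\omega$ also grow at most logarithmically. The pairing of $\tau$ with $\nu/\omega$ is a single-valued holomorphic function on $W_x^\circ$. It extends across the lines $\C q_b$ by the growth bound, and across the origin by Hartogs' theorem. It is homogeneous of degree $-k$, so it vanishes. By \eqref{normal} it follows that $\tau=\nu(q)/\omega$ for a holomorphic map $\nu:W_x^\circ\to N_x$.

The Hodge norm $\int|\nu(q)|^2/|q|$ is a Hermitian expression in the periods of $\tau$. Hence $\nu(q)$ also grows at most logarithmically, and it extends to $W_x$. It is homogeneous of degree $1-k$. If $k>1$ it vanishes. If $k=1$ it is constant, and we replace $Q$ by $Q-2\nu$. The condition $V_1\in H'$ determines $Q$ modulo $W_x$.
\end{proof}

\begin{defn}
Let $\cP_F$ be the set of pairs $(x,Q)$ given by Proposition \ref{formal}. It is a connected complex manifold of dimension four. Let $\cH_B\subset\cM_B$ be the Zariski closure of its image under the holonomy map.
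\end{defn}

The variety $\cH_B$ is irreducible. Since $\cP_F$ is canonically attached to $\cT_F$, Theorem \ref{main}(3) is immediate. We do not yet know that $\cH_B$ is a proper subvariety.

\subsection{Cylinders and trace identities}\label{ss:cyl}

Let $q\in\cN$. The core curve of a flat cylinder of $q$ has two lifts to $\Sigma$, which define opposite elements of $H^*$. I choose one, and write $c$ for the cylinder, its core and this element. Two cylinders are \emph{equivalent} if their classes are proportional on $H'$. By (F1) there is then a \emph{relation}
\[
ac-a'c'\in\Ann(H'),
\]
where, for suitable lifts, $a$ and $a'$ are positive even integers. Cylinders and relations persist under small deformations in $\cN$.

\begin{prop}\label{trace}
For every relation, $\Tr(c^a)=\Tr(c'^{\,a'})$ on $\cH_B$.
\end{prop}
\begin{proof}
Perturb $q$ so that $x$ is general, and take $Q$ as in Proposition \ref{formal}. In flat coordinates on the $a$-fold cover of $c$ and the $a'$-fold cover of $c'$, equation \eqref{oper} becomes two Hill equations with analytic potentials. They have the same period and the same formal WKB period. By Lemma \ref{hill} their monodromies have the same trace for all $\eps$. The identity therefore holds on an open subset of $\cP_F$, and hence on $\cH_B$.
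\end{proof}

Call a finite union of equivalence classes of cylinders \emph{spanning} if the classes $c$ span $H^*$.

\begin{prop}\label{span}
The relations in a spanning family span $\Ann(H')$. For every regular $x$, some $q\in W_x^\circ$ has two spanning families with no direction in common.
\end{prop}
\begin{proof}
Let the $c_i$ form an equivalence class, oriented in the same direction, with heights $h_i$. Wright's cylinder deformation theorem \cite{Wright} says that $\sum h_ic_i$ is Poincar\'e dual to an element of $H'$, so it lies in $\Ann(H'')$. It is nonzero on $\omega$. Thus each $c_i$ is a multiple of this sum plus a combination of relations. Since $H^*=\Ann(H'')\oplus\Ann(H')$, the first assertion follows.

The span of all the cylinders of $q$ has maximal dimension on an open $GL_2^+(\R)$-invariant subset of $\cN$, and there it is locally constant. In moduli space, a proper closed invariant subset is a finite union of affine invariant submanifolds of smaller dimension \cite{EMM}. So the span extends to a local subsystem $\mathcal S\subset H^*$ on $\cN$, which contains the class of every cylinder.

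To show that $\mathcal S=H^*$, take $x$ general and $t$ close to a branch value with $\beta$ short. Let $\gamma_1$ be the cycle with $m_1=2$. The $\gamma_j$ lie over short saddle connections with equal periods, which we rotate to be horizontal. The rational space $H'_\R\cap\Ann(\gamma_1)$ contains $\im\omega$ and $v$. Perturb $\im\omega$ within it to $\eta+sv$, with $\eta$ rational and $s$ irrational. On $\Sigma\setminus\bigcup\gamma_j$ the periods of $\im\omega$ are now rational, so every horizontal leaf is closed or is a saddle connection.

Let $z$ be the zero that $\gamma_1$ joins to the pole. Suppose that another horizontal saddle connection joins $z$ to a different singularity. Its lift is a cycle on which $v$ takes the value $\pm2$ or $\pm2\pm1$. Then $\im\omega$ is irrational on this cycle, which is absurd. So the two remaining prongs at $z$ close up into a loop. The cylinders on the two sides of this loop have classes differing by $\pm\gamma_1$. Hence $\gamma_1\in\mathcal S$.

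By Lemma \ref{vanishing}, the component of $\gamma_1$ in $\Ann(H'')$ is $\sum m_j\gamma_j/\sum m_j$. By independence and Example \ref{counts}, this is neither $0$ nor $\gamma_1$. Lemma \ref{irred} now gives $\mathcal S=H^*$.

Choose a differential with a spanning family which is recurrent for the Teichm\"uller flow and has no horizontal or vertical cylinder. Its close returns supply further spanning families, whose directions tend to the contracted direction. So the differentials with two spanning families as required form a nonempty open invariant set. Its complement cannot contain $W_x^\circ$. Indeed, an affine invariant submanifold containing an open subset of $W_x^\circ$ has a real tangent space containing $W_x/\omega$, and so has dimension four.
\end{proof}

\subsection{Coordinates near infinity in the character variety}\label{ss:chart}

From now on fix a regular $x$ and a differential $q$ as in Proposition \ref{span}, with families $\mathcal C$ and $\mathcal C'$. In each family choose relations forming a basis of $\Ann(H')$. If numbers $L_c$ are given, with $L_{-c}=-L_c$, the rule
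\begin{equation}\label{defu}
ac-a'c'\longmapsto aL_c-a'L_{c'}
\end{equation}
on these two bases defines two vectors $u,u'\in H/H'$.

Put $h_\theta=\re(e^{-i\theta}\omega)\in H_\R$. A cylinder is \emph{transverse} on a closed sector of $\C^\times$ if $h_{\arg\zeta}(c)\ne0$ throughout the sector.

\begin{lemma}\label{harmonic}
Fix finitely many closed sectors. For large $R$ there is a neighbourhood $U_R$ of $\sigma(R^2q)$ in $\cH^\circ_{\Dol,x}$ with the following property. Let $\xi\in U_R$, with spectral form $\omega_\xi$, and let $c\in\mathcal C\cup\mathcal C'$ be transverse on one of the sectors. There the holonomy of $\nabla_\zeta$ along $c$ has an eigenvalue $\pm e^{L_c(\zeta)}$, where
\[
L_c(\zeta)=\zeta^{-1}\omega_\xi(c)+\zeta\,\overline{\omega_\xi(c)}+r_c(\zeta).
\]
The function $r_c$ is holomorphic and tends to $0$ uniformly as $R\to\infty$. There is a class $V_0\in H'+H^{1,0}$, depending only on $\xi$, such that $r_c(0)=V_0(c)$ and $r_c(\infty)=-\overline{V_0(c)}$.
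\end{lemma}
\begin{proof}
In a flat coordinate the harmonic metric of $\sigma(R^2q)$ is $\operatorname{diag}(e^w,e^{-w})$, where $\Delta w$ is a positive constant times $R^2\sinh 2w$. On compact sets without zeros or poles, $w$ and its derivatives are exponentially small in $R$. This is the usual interior estimate from the maximum principle \cite{Min}. In a holomorphic eigenframe of $\varphi$ we therefore have
\begin{equation}\label{decouple}
\nabla_\zeta=d+(\zeta^{-1}\omega_\xi+\zeta\bar\omega_\xi)\operatorname{diag}(1,-1)+A_0+\zeta A_1,
\end{equation}
with $A_0,A_1$ exponentially small and $A_0$ off-diagonal. By continuity $A_0$ and $A_1$ remain small on a neighbourhood $U_R$.

For $|\zeta|\le1$ apply Lemma \ref{riccati}. For $|\zeta|\geq1$ use the fact that $\nabla_{-1/\bar\zeta}$ is the conjugate dual of $\nabla_\zeta$. The limit at $0$ is given by the class $V_0$ of Lemma \ref{V0}. This class is continuous in $\xi$ and vanishes on the Hitchin section. Since $\xi$ lies in the abelian surface defined by $H'$, its $(0,1)$-part lies in $H'$.
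\end{proof}

Call $\theta$ \emph{generic} if the measured foliation $\mathcal F_\theta$ defined by $|\re(e^{-i\theta}\omega)|$ has no saddle connection and is uniquely ergodic. Almost every $\theta$ is generic \cite{KMS}. A \emph{tube} about $h_\theta$ is the set of $s\in H$ such that $\re s$ is large and lies in a small open cone about $h_\theta$. There is no condition on $\im s$. I shrink tubes as necessary, and orient all cylinders so that $h_\theta(c)>0$.

\begin{lemma}\label{chart}
For generic $\theta$ there is a holomorphic map $\rho$ from $H$ to the $SL_2$ character variety with the following properties.
\begin{enumerate}
\item On a tube about $h_\theta$, each $c\in\mathcal C\cup\mathcal C'$ has an eigenvalue $\pm e^{\ell_c(s)}$ with
\[
\ell_c(s)=s(c)+b_c+O(e^{-\kappa|\re s|}),
\]
for constants $b_c$ and $\kappa>0$.
\item At $\zeta=e^{i\theta}$, the connection attached to $\sigma(R^2q)$ is $\rho(s_R)$, where $s_R$ is real and $s_R/R\to2h_\theta$.
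\end{enumerate}
\end{lemma}
\begin{proof}
Use complex shear coordinates for an ideal triangulation, with sum zero at each puncture \cite{FG}. Their real points parametrise the Fuchsian component. They also parametrise measured foliations $\mu(s)$, and $s$ is linear in the intersection numbers of $\mu(s)$ with the edges. Up to sign, the trace of a simple closed curve $c$ is a finite positive combination of exponentials of linear forms in $s$. After scaling, the maximum of these forms is $i(c,\mu(s))$.

Deform the real part of the periods of $e^{-i\theta}\omega$ to a class $h$ near $h_\theta$, and call the resulting foliation $\mathcal F(h)$. The flat geodesic representing an edge contains no leaf of $\mathcal F_\theta$. It therefore remains quasi-transverse to $\mathcal F(h)$, and its transverse measure is linear in $h$. So the shear coordinates of $\mathcal F(h)$ are linear in $h$. This linear map is injective, because $i(c,\mathcal F(h))=h(c)$ and the cylinders span. Use it to identify the shear coordinates with $H$. Near the ray through $h_\theta$, the trace of $c$ then has the single dominant exponential $e^{s(c)}$. This proves (1).

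For (2), follow Wolf's argument \cite{Wolf}. By \eqref{decouple}, every simple closed curve satisfies
\[
\log|\Tr\rho(s_R)(c)|\le2R\,i(c,\mathcal F_\theta)+o(R).
\]
Hence $s_R/R$ is bounded, and every limit $\mu$ has $i(\mu,\mathcal F_\theta)=0$. By unique ergodicity $\mu$ is a multiple of $\mathcal F_\theta$. Lemma \ref{harmonic} shows that the multiple is $2$.
\end{proof}

\begin{remark}[Lifting paths]\label{lift}
Choose cylinders forming a basis of $H^*$. The corresponding $\ell_c$ give a map which is $C^1$-close to an affine isomorphism, so it has an inverse on a smaller tube. Consider a path in $\cM_B$ with continuous logarithms of eigenvalues $L_c=y(c)+O(1)$, where $y$ stays sufficiently deep in that tube. If the path starts at $\rho(s)$ with $L_c=\ell_c(s)$, then it lifts through $\rho$, with $L_c=\ell_c(s)$ and $s=y+O(1)$ throughout.

Indeed, define $s$ by inverting the basis functions. The set of times at which the path equals $\rho(s)$ is closed. It is also open, because $\cM_B$ is smooth of dimension $2n$ and the basis functions are local coordinates at such a point. By Lemmas \ref{harmonic} and \ref{chart}, this applies to the twistor lines through $U_R$, after shrinking $U_R$, on a fixed small sector about $\arg\zeta=\theta$.
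\end{remark}

Apply \eqref{defu} to the $\ell_c$ to obtain holomorphic maps $u,u'$ from the tube to $H/H'$.

\begin{prop}\label{compare}
The variety $\cH_B$ has dimension four. At points of the tube with $|u|\le1$,
\[
|u(s)-u'(s)|\le Ce^{-\kappa|\re s|}\,|u(s)| .
\]
If $u(s)=0$, then $\rho(s)$ satisfies the equations of $\cH_B$.
\end{prop}
\begin{proof}
Each of $u,u'$ is the projection $H\to H/H'$, plus a constant, plus $O(e^{-\kappa|\re s|})$. So $Z=\{u=0\}$ is a connected four-dimensional graph over a tube in $H'$.

I claim that $\rho(Z)$ contains an open set of opers from $\cP_F$. Fix a large $R$. The twistor line through $\sigma(R^2q)$ and an oper section \eqref{oper} through the same point are both germs of sections of $\cM_{\Hod}$. Join them by a path of such germs, linear in local coordinates. Then move $(x,q)$ slightly in $\cN$ to make $x$ general, and move $Q$ to a structure given by Proposition \ref{formal}. Along this compact family, Lemma \ref{riccati} gives $L_c=R\omega(c)/\eps+O(1)$ for $\arg\eps=\theta$. For small $\eps$ the whole path lifts to the tube, by Remark \ref{lift}.

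At the end of the path $L_c=R\omega(c)/\eps+O(\eps)$. No constant term appears, because such a term would be an imaginary class of type $(1,0)$ by Lemma \ref{V0}. Thus $u$ and $u'$ are small there, and Proposition \ref{trace} forces them to vanish. As $(x,q)$ varies in $\cN$, the class $\omega$ fills an open subset of $H'$. These opers therefore fill an open subset of $Z$, proving the claim.

By analytic continuation, $u'$ and the equations of $\cH_B$ vanish on all of $Z$. In particular the constants in $u$ and $u'$ agree, so $u-u'$ and its derivatives are $O(e^{-\kappa|\re s|})$. This difference vanishes on $Z$, and the distance from $s$ to $Z$ is $O(|u(s)|)$. The inequality follows. Near one of the opers above, Proposition \ref{trace} shows that $\cH_B$ is contained in $\rho(Z)$. Hence $\dim\cH_B=4$.
\end{proof}

\subsection{The twistor lines lie in $\cH_B$}\label{ss:lines}

\begin{thm}\label{betti}
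For regular $x$ and every $\zeta\in\C^\times$, the holonomy of $\nabla_\zeta$ identifies $\cH_{\Dol,x}$ with $\cH_B$.
\end{thm}
\begin{proof}
The families $\mathcal C$ and $\mathcal C'$ have no common direction. So we can cover $\C^\times$ by finitely many closed sectors, on each of which one family is transverse. Arrange that the overlaps are small sectors about generic directions.

Let $\xi\in U_R$. On the $j$-th sector apply \eqref{defu} to the functions $L_c(\zeta)$ of the transverse family, and call the result $u_j(\zeta)\in H/H'$. The leading terms cancel, since $\omega_\xi,\bar\omega_\xi\in H'$. Thus $M=\max_j\sup|u_j|$ is finite, and $M\le1$ for large $R$. On the overlaps, Remark \ref{lift} and Proposition \ref{compare} give
\[
|u_j-u_{j+1}|\le CM\,e^{-\kappa'R(|\zeta|+|\zeta|^{-1})},
\]
with $C$ and $\kappa'>0$ independent of $R$.

Glue the $u_j$ by a partition of unity in $\arg\zeta$ to obtain a bounded function $f$. It satisfies
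\[
|\bar\partial f|\le CM\,|\zeta|^{-1}e^{-\kappa'R(|\zeta|+|\zeta|^{-1})}.
\]
The Cauchy transform of $\bar\partial f$ is uniformly $o(1)M$ as $R\to\infty$. Subtracting it from $f$ leaves a bounded holomorphic function on $\C^\times$, which is a constant $e$. So every $u_j$ is within $o(1)M$ of $e$.

By Lemma \ref{harmonic}, $f(0)$ lies in the image of $H^{1,0}$ and $f(\infty)$ lies in the image of $H^{0,1}$. These are complementary subspaces of $H/H'$, close to those for the fixed differential $q$. Therefore $|e|=o(1)M$, and so $M=o(1)M$. For large $R$ this means $M=0$. By Proposition \ref{compare}, $\nabla_\zeta$ lies in $\cH_B$ on the overlaps, and hence for all $\zeta$.

The correspondence is real analytic and $\cH^\circ_{\Dol,x}$ is connected. So it maps $\cH^\circ_{\Dol,x}$, and its closure, into $\cH_B$. The dimensions agree, so the image contains an open subset of the smooth locus of $\cH_B$. That locus is connected and dense, and the same continuation argument gives the opposite inclusion.
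\end{proof}

\subsection{Algebraicity in the de Rham structure}\label{ss:dR}

The locus $\cH_{\dR,x}$ is a closed irreducible analytic subset of $\cM_{\dR}$. I prove that it is algebraic by counting sections, in the manner of Siegel and Andreotti \cite{And}.

\begin{thm}\label{derham}
For regular $x$ the locus $\cH_{\dR,x}$ is algebraic. These loci form an algebraic family which is a union of isomonodromy leaves.
\end{thm}
\begin{proof}
The image of $\sigma(W_x)$ is a real analytic fourfold in the Fuchsian component, and it lies in $\cH_B$. Its complexification is therefore a smooth branch of $\cH_B$. By Theorem \ref{betti} this branch is a hyperk\"ahler submanifold. Its twistor lines form a smooth complex fivefold $\mathcal Z\subset\cM_{\Hod}$ along $\sigma(W_x)$.

The germ of $\mathcal Z$ at $\sigma(0)$ is invariant under the circle action. The Hitchin base has weight $2$, and the symplectic form has weight $1$. So there are local coordinates $(\zeta,w_1,w_2,y_1,y_2)$ of weights $(1,2,2,-1,-1)$, in which $\sigma(W_x)=\{\zeta=y=0\}$.

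Embed $\cM_{\Hod}$ equivariantly in a projective space. Let $f$ be a form of degree $d$ and of a single weight which is nonzero on $\mathcal Z$. Its weight is $O(d)$. In an equivariant trivialisation it is a series in monomials $\zeta^jw^\beta y^\alpha$ with
\[
j+2|\beta|-|\alpha|=O(d).
\]
Order these monomials first by $j$, then by $|\alpha|$, and then lexicographically. For the least $j$, the quotient $f/\zeta^j$ restricts to a nonzero holomorphic section of $\mathcal O(d)$ on $\cH^\circ_{\Dol,x}$. On a general $B_q$ this section has multiplicity at most $d\deg B_q$ at the origin. So the leading monomial has $|\alpha|=O(d)$, and consequently $j$ and $|\beta|$ are $O(d)$.

There are $O(d^5)$ possible leading monomials, so the Zariski closure of $\mathcal Z$ has dimension five. It is irreducible and $\C^\times$-invariant. Its fibre at $\zeta=1$ is thus an irreducible algebraic fourfold containing an open subset of $\cH_{\dR,x}$, and the two coincide.

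The family is a union of isomonodromy leaves because $\cH_B$ is independent of $x$. For its algebraicity, pass to a finite cover of $F$ carrying the spin structure. The condition $V_1\in H'$ is algebraic, so $\cP_F$ descends to an algebraic variety. Near a general point $o\in\cP_F$, the family is the union of the leaves through $\cP_F$, by the proof of Proposition \ref{compare}. The isomonodromy foliation is algebraic, so the jets of $\cH_{\dR,x}$ at $o$ are algebraic functions of $o$.

The equations of $\cH_{\dR,x}$ in each degree are therefore the solutions of a linear system over the function field of $\cP_F$. At a very general $o$, all of these systems have their generic rank. They define an algebraic family whose very general fibre is $\cH_{\dR,x}$. Its closure is the required family, since both total spaces are irreducible of dimension six.
\end{proof}

\section{Consequences for hyperbolic surfaces}\label{s:hyp}

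For regular $x$ the point $\sigma(0)$ belongs to $\cH_{\Dol,x}$. Theorem \ref{betti} and the density of the regular points therefore give
\begin{equation}\label{fuchsian}
\cT_F\subset\cH_B .
\end{equation}

\begin{cor}
The flex and Desboves loci are totally geodesic for the Weil--Petersson metric.
\end{cor}
\begin{proof}
The totally real fourfold $\cT_F$ is Zariski dense in $\cH_B$. So a dense open set of $x\in\cT_F$ consists of regular points at which $\cH_B$ is smooth. Near such a point the Fuchsian locus of $\cH_B$ is a real fourfold. It contains both $\cT_F$ and the image of $\sigma(W_x)$, so these coincide near $x$.

Up to a constant, the derivative of the Hitchin parametrisation at $0$ sends $q$ to the Beltrami differential $\bar q/g_x$, where $g_x$ is the hyperbolic metric \cite{Wolf}. Hence $\int\nu\bar q/g_x=0$ for $\nu\in N_x$ and $q\in W_x$. The holomorphic splitting $T^*\cT|_{\cT_F}=W\oplus N$ is thus orthogonal, and so it is parallel for the Chern connection. The Weil--Petersson metric is K\"ahler, so the second fundamental form of $\cT_F$ vanishes on a dense open set, and therefore everywhere.
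\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{eg}
Let $c$ and $c'$ be equivalent cylinders of any differential in $\cN$. By Proposition \ref{trace} and \eqref{fuchsian}, the ratio of the hyperbolic lengths of their core curves is constant on $\cT_F$. It equals the ratio of their flat circumferences.
\end{eg}

\appendix
\section{Two estimates for periodic equations}\label{s:ode}

\begin{lemma}\label{riccati}
Consider $\psi'=(f\operatorname{diag}(1,-1)+B)\psi$ on a circle of fixed length, where $\re f\ge\Lambda$ and $|B|\le b$. If $\Lambda/b$ is sufficiently large, the monodromy has an eigenvalue with logarithm
\[
\oint(f+B_{11})+O(b^2/\Lambda).
\]
This logarithm depends holomorphically on holomorphic parameters.
\end{lemma}
\begin{proof}
The slope $y=\psi_2/\psi_1$ satisfies $y'=-2fy+O(b)(1+|y|^2)$. The return map therefore sends a disc $|y|\le Cb/\Lambda$ into its interior, and has a unique fixed point there. Integrate $(\log\psi_1)'=f+B_{11}+B_{12}y$ along the periodic solution.
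\end{proof}

\begin{lemma}\label{hill}
Consider two equations $\psi''=(\eps^{-2}+p(z))\psi$, with potentials holomorphic near $\R$ and of the same real period. If their formal WKB periods agree, then their monodromies have the same trace for every $\eps$.
\end{lemma}
\begin{proof}
The formal logarithmic derivative $S=\eps^{-1}+\sum_{j\ge1}\eps^jS_j$ is given by
\[
S_1=p/2,\qquad 2S_{j+1}=-S_j'-\sum_{i=1}^{j-1}S_iS_{j-i}.
\]
On a strip $|\im z|<r\le1$ where $p$ is bounded, use the Nagumo norms $\|f\|_j=\sup|f(z)|(r-|\im z|)^j$. Cauchy's estimate gives $\|f'\|_{j+1}\le e(j+1)\|f\|_j$. Induction gives $\|S_j\|_j\le C^jj!$.

Truncate $S$ at order $\lfloor\kappa/|\eps|\rfloor$, with $\kappa>0$ small. On $\R$ the truncation solves the Riccati equation up to $O(e^{-\kappa'/|\eps|})$. For imaginary $\eps$, the two approximate solutions obtained from $\pm\eps$ are bounded above and below on one period, and their Wronskian has size $|\eps|^{-1}$. The even terms of $S$ have zero period, because $S_{\rm even}=-\frac12(\log S_{\rm odd})'$. By variation of constants, the trace is $2\cosh$ of the truncated WKB period, up to an error exponentially small in $1/|\eps|$.

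The difference of the two traces is an entire function of $1/\eps$ of exponential type which decays exponentially along a line. Such a function vanishes identically \cite{Levin}.
\end{proof}

\end{document}
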